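\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Roots of hyperbolic polynomials and local smoothing]
{Decoupling for the roots of hyperbolic polynomials and local smoothing}
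\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a decoupling theorem for the graphs of the roots of an arbitrary analytic family of real-rooted polynomials. Nothing is assumed about multiplicities or curvature. As an application we obtain local smoothing estimates with the optimal gain of $1/p$ derivatives for G\r{a}rding hyperbolic operators, in particular for all symmetric hyperbolic systems with constant coefficients. In $n\le 7$ space dimensions they hold for $p\ge 2(n+1)/(n-1)$, which is the Bourgain--Demeter range for the wave equation. In higher dimensions they hold for $p\ge 2+6/(n+1)$.
\end{abstract}

\maketitle

\subsection{Introduction}

By a theorem of Peral \cite{Peral} and Miyachi \cite{Miyachi}, a solution $U$ of the wave equation in $n\ge2$ space dimensions loses $(n-1)(\frac12-\frac1p)$ derivatives in $L^p$, $2\le p<\infty$, at a fixed time. Sogge \cite{Sogge} discovered that an average in time is more regular. He conjectured that, for $p\ge 2n/(n-1)$, the solution with data $(f,0)$ satisfies
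\begin{equation}\label{eq:LS}
 \|U\|_{L^p([0,1]\times\R^n)}\le C\|f\|_{W^{s,p}(\R^n)}\quad\text{for all } s>s_p:=(n-1)\Big(\frac12-\frac1p\Big)-\frac1p .
\end{equation}
(Here $W^{s,p}$ is the Bessel potential space.) The exponent $s_p$ cannot be lowered. After Wolff's work \cite{Wolff}, Bourgain and Demeter \cite{BD15} proved \eqref{eq:LS} for $p\ge 2(n+1)/(n-1)$. Their result was extended to indefinite cones and to variable coefficients in \cite{BD17,BHS}. The conjecture was proved for $n=2$ in \cite{GWZ}, and a proof for $n=3$ was recently given in \cite{OpenAI}. All these results concern a characteristic root which is \emph{smooth} away from the origin and whose Hessian has the \emph{maximal rank} $n-1$.

The roots of a general hyperbolic polynomial have neither property. Already in crystal optics they have conical points and their curvature changes sign. In general they are Lipschitz, by Bronshtein's theorem \cite{Bronshtein}. Rainer \cite{Rainer} showed that the roots of a G\r{a}rding hyperbolic polynomial are difference-convex, that they can be chosen of class $W^{2,1}$ along $C^{1,1}$-curves, and that this is the best Sobolev regularity available. It is far too little for a representation of the solution by Fourier integral operators. Estimates in $L^p$ for systems with multiple roots have been studied at fixed times, e.g.\ in \cite{Hieber,KR}. We do not know of an earlier sharp local smoothing estimate for general hyperbolic systems.

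In this paper we show that both hypotheses can be dropped. Put
\begin{equation}\label{eq:pn}
 p_n:=2+\frac4{\nu_n},\qquad \nu_n:=\min\Big\{n-1,\Big\lfloor\frac{2n+4}3\Big\rfloor\Big\}.
\end{equation}
Thus $p_n=2(n+1)/(n-1)$ for $2\le n\le7$, and $p_n\le 2+6/(n+1)$ for $n\ge8$. We prove in Theorem \ref{thm:systems} that \emph{\eqref{eq:LS} holds for $p\ge p_n$ for every symmetric hyperbolic system with constant coefficients}. More generally, by Theorem \ref{thm:operators}, every $L^2$-estimate for a G\r{a}rding hyperbolic operator implies a space-time $L^p$-estimate, $p\ge p_n$, with any additional loss larger than $s_p$. The exponent is optimal, see Remark \ref{rem:optimal}. We do not reach Sogge's range of $p$, and for $n\ge8$ we do not reach that of Bourgain and Demeter.

These estimates rest on a statement about the roots, Theorem \ref{thm:main}. At each scale $\delta$, the union of their graphs can be covered by boxes in which a cluster of roots is affine up to $O(\delta)$ and splits off holomorphically, and these boxes satisfy a decoupling inequality. The constants are uniform over all bounded families of a given degree.

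As a byproduct we obtain a decoupling inequality for every smooth hypersurface in every dimension, see Corollary \ref{cor:smooth}. Decoupling without curvature assumptions was proposed in \cite{BDK}. It was established in $\R^3$ in \cite{LY1,GMO} and in $\R^4$ in \cite{LY2}. (The $\ell^p$-inequalities of \cite{LY1,LY2} involve the number of boxes, whereas ours involves their volumes.)

We use the decoupling theorem of \cite{BD17} and the iteration of Pramanik and Seeger \cite{PS}. The idea of treating a neighborhood of the degenerate set by rescaling is taken from Li and Yang \cite{LY1,LY2}. The main new point is that no quantitative information on degeneracy is needed. We make a single step for a single polynomial, using a stratification, with no control of the constants. Bronshtein's theorem shows that this step stays in a compact class of polynomials, and compactness allows us to iterate it.

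\subsection{Hyperbolic polynomials and blocks}

Let $k=n-1\ge1$. We use the maximum norm and put
\[
 I:=[-1,1]^k,\qquad \D:=\{\eta\in\C^k:|\eta|<2\},\qquad \Omega:=\D\times\{\si\in\C:|\si|<5\}.
\]

\begin{definition}
Let $\cH_d$ be the set of polynomials $P(\eta,\si)$, monic in $\si$ and of degree between $1$ and $d$, such that the coefficients are holomorphic in $\eta\in\D$, all roots satisfy $|\si|\le1$, and all roots are real if $\eta$ is real.
\end{definition}

By Montel's theorem, $\cH_d$ is compact for locally uniform convergence of the coefficients. For $\delta\ge0$ we set
\[
 X_\delta(P):=\{(\eta,\si)\in I\times\R:\ |\si-\la|\le\delta\text{ for some root $\la$ of }P(\eta,\cdot)\}.
\]

\begin{definition}
A \emph{block} for $P\in\cH_d$ is a real affine bijection
\[
 T(\eta,\si)=(L_T\eta,\ \ell_T(\eta)+h_T\si),\qquad h_T>0,
\]
such that $T(\Omega)\subseteq\Omega$ and, for each $\eta\in\D$, the polynomial $P(T(\eta,\cdot))$ has a root in $|\si|\le1$ and no root in $1<|\si|<5$. We call $h_T$ its \emph{height} and $\Theta_T:=L_T((-2,2)^k)$ its \emph{base}.

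The block is \emph{strict} if $T(\overline\Omega)\subseteq\Omega$ and, for each $\eta\in\overline\D$, there is a root in $|\si|\le\frac12$ and no root in $\frac12<|\si|\le6$.
\end{definition}

If $T$ is a block, the roots of $P\circ T$ in the closed unit disc are the roots of a polynomial $P_T\in\cH_d$. The following facts are immediate from the definitions and the continuity of the roots.

\begin{lemma}\label{lem:blocks}
Let $P\in\cH_d$.
\begin{enumerate}
\item The identity is a block for $P$.
\item If $T$ is a block for $P$ and $T'$ is a block for $P_T$, then $TT'$ is a block for $P$. Its height is $h_Th_{T'}$ and its base lies in $\Theta_T$.
\item A strict block for $P$ is a block for all $P'\in\cH_d$ sufficiently near $P$.
\end{enumerate}
\end{lemma}

\subsection{Decoupling inequalities}

Throughout, $2\le p<\infty$ and $\beta:=\frac12-\frac1p$, so that $s_p=k\beta-\frac1p$. The \emph{spectrum} of a Schwartz function is the support of its Fourier transform. We need two known inequalities. The first follows by interpolation between $p=2$ and $p=\infty$.

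\begin{lemma}\label{lem:trivial}
Let $\varrho_1,\dots,\varrho_J$ be Fourier transforms of measures of mass at most $C_0$, with $\sum|\varrho_j|^2\le A$. Then, with $C$ depending only on $C_0$,
\begin{align*}
 \Big(\sum\|\varrho_j(D)f\|_p^p\Big)^{1/p}&\le CA^{1/p}\|f\|_p,\\
 \Big\|\sum\varrho_j(D)G_j\Big\|_p&\le CA^{1/p}J^{2\beta}\Big(\sum\|G_j\|_p^p\Big)^{1/p}.
\end{align*}
\end{lemma}

\begin{theorem}[{\cite[Theorem 1.1]{BD17}}]\label{thm:BD}
Let $Q$ be a nondegenerate real quadratic form on $\R^r$, let $K,\ep>0$ and $0<t\le1$, and let $y_j$ be $t$-separated points with $|y_j|\le K$. If $G_j$ has spectrum in
\[
 \{(y,\si)\in\R^r\times\R:\ |y-y_j|\le Kt,\ |\si-Q(y)|\le Kt^2\},
\]
then
\[
 \Big\|\sum G_j\Big\|_p\le C\,t^{-\gamma_r-\ep}\Big(\sum\|G_j\|_p^p\Big)^{1/p},\qquad \gamma_r:=\max\Big\{r\beta,\ 2r\beta-\frac2p\Big\}.
\]
\end{theorem}

By a linear change of variables, $C$ is uniform if $Q$ ranges over a compact set of nondegenerate forms. By Fubini's theorem, the inequality also holds for functions on $\R^{r+1}\times\R^{r'}$ whose spectra lie in the cylinders over these sets.

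Since we are interested in homogeneous polynomials, we work with cones. The \emph{cone over} $E\subseteq\R^{k+1}$ is
\[
 \{(w\zeta,w)\in\R^{k+2}:\ \zeta\in E,\ 1\le w\le4\}.
\]
An affine bijection of $\R^{k+1}$ induces a linear map of $\R^{k+2}$ which preserves $w$. For $\chi\in C_c^\infty(\R^{k+1})$, let $\chi(D)$ be the Fourier multiplier with symbol $(w\zeta,w)\mapsto\chi(\zeta)$, acting on functions with spectrum in $1\le w\le4$. Let $\|\chi\|_*$ be its operator norm with respect to $L^p$. This norm is submultiplicative and invariant under affine changes of $\zeta$. It is bounded if $\chi$ has bounded support and bounded derivatives up to order $k+3$.

\subsection{Roots along a stratum}

Fix $P\in\cH_d$. The compact set $X:=X_0(P)$ is definable in the o-minimal structure $\R_{\mathrm{an}}$, that is, globally subanalytic.

\begin{definition}
A point $\zeta_0$ of a subset $Y\subseteq X$ is \emph{regular} if there is a splitting of the coordinates $\eta=(u,v)\in\R^m\times\R^c$ such that near $\zeta_0$:
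\begin{enumerate}
\item $Y$ is the graph $(v,\si)=\Phi(u)=(\psi(u),\phi(u))$ of a real analytic map on an open subset of $\R^m$.
\item The multiplicity of $\phi(u)$ as a root of $P(u,\psi(u),\cdot)$ is constant.
\item There is $\theta\in\R^{c+1}\setminus\{0\}$ such that the Hessian of $g:=\theta\cdot\Phi$ has constant rank $r$, and the Hessian of every linear combination of the components of $\Phi$ has rank at most $r$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:strata}
Every nonempty compact definable $Y\subseteq X$ has a compact definable subset $Y'$ of smaller dimension such that all points of $Y\setminus Y'$ are regular. (If $Y$ is finite, $Y'$ is empty.)
\end{lemma}

\begin{proof}
Decompose $Y$ into finitely many analytic cells on which the multiplicity is constant, see \cite[4.2]{DM}. Let $m=\dim Y$. Since $X$ has finite fibers over $I$, each cell of dimension $m$ is a graph as in (1). On such a cell, let $r$ be the maximum of the rank of $D^2(\theta\cdot\Phi)(u)$ over all $u$ and $\theta$, and fix $\theta\ne0$ for which it is attained. The rank of $D^2(\theta\cdot\Phi)$ is less than $r$ only on a proper analytic subset of the cell, which is definable. Let $Y'$ be the closure of the union of these subsets, the frontiers of all cells, and the cells of dimension less than $m$.
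\end{proof}

\begin{lemma}\label{lem:leaves}
Let $\zeta_0$ be a regular point, and translate $u$ so that it corresponds to $u=0$.
\begin{enumerate}
\item There is a splitting $u=(y,z)\in\R^r\times\R^{m-r}$ such that $D_y^2g(0)$ is invertible, and there are analytic local coordinates $(a,z)$, given by
\[
 y=a+\Gamma(a)z
\]
with a matrix function $\Gamma$, such that on each \emph{leaf} $\{a=\mathrm{const}\}$ the gradient of $g$ is constant and $\Phi$ is affine.
\item There is $C>0$ such that, for all complex $(u,v)$ near $(0,\psi(0))$, at least one root of $P(u,v,\cdot)$ satisfies $|\si-\phi(u)|\le C|v-\psi(u)|$, and every root which does not satisfy this has $|\si-\phi(u)|\ge1/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The statement on $g$ is classical \cite{HN}; we recall the proof. Choose the splitting so that $D^2_yg(0)$ is invertible. Then $\pi=\nabla_yg$ and $z$ are local coordinates. Since $D^2g$ has rank $r$, we have $\nabla_zg=G(\pi)$ for some $G$. The function $g^*=\pi\cdot y-g$ satisfies $dg^*=y\cdot d\pi-G(\pi)\cdot dz$. So $g^*$ and $y=\partial_\pi g^*$ are affine in $z$ for fixed $\pi$. Let $a$ be the value of $y$ at $z=0$.

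The tangent space of a leaf is the kernel $K$ of $D^2g$. Let $\Phi_j$ be a component of $\Phi$. For small $t$ the form $D^2g+tD^2\Phi_j$ is nondegenerate on a complement of $K$ and has rank at most $r$. Hence its Schur complement $tD^2\Phi_j|_K+O(t^2)$ vanishes. Thus $D^2\Phi_j|_K=0$, and $\Phi_j$ is affine on the leaves.

(2) Let $e$ be the multiplicity at $\zeta_0$. The $e$ roots near $\phi(0)$ are the roots of a factor
\[
 (\si-\phi(u))^e+\sum_{j=1}^e b_j(u,v')(\si-\phi(u))^{e-j},\qquad v':=v-\psi(u),
\]
with holomorphic $b_j$. The other roots stay away from $\phi(0)$. For real $u$ and $v'=0$, all roots of this factor equal $\phi(u)$. By Bronshtein's theorem \cite{Bronshtein,PR}, the ordered roots of a monic real-rooted polynomial with smooth coefficients are locally Lipschitz. Therefore $|b_j|\le C|v'|^j$ at real points. So the Taylor coefficients of $b_j$ in $v'$ of order less than $j$ vanish identically, and the same bound holds at complex points. This implies (2).
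\end{proof}

\subsection{Decoupling for the roots}\label{sec:main}

We attach a weight $W_T$ to each block and treat two cases at once:
\begin{itemize}
\item[(A)] $p_n\le p<\infty$ and $W_T:=h_T^{-s_p}$;
\item[(B)] $2\le p\le2+4/k$ and $W_T:=|\det L_T|^{-\beta}$.
\end{itemize}
In both cases $W_{TT'}=W_TW_{T'}$. Fix one of the cases and $\ep>0$.

\begin{definition}
Let $q>0$. A finite family of pairs $(T_i,\chi_i)$ is \emph{$q$-admissible} for $P$ if the following holds, where $h_i,\Theta_i,W_i$ refer to $T_i$.
\begin{enumerate}
\item $T_i$ is a strict block for $P$ with $h_i\le\frac12$. The function $\chi_i$ is smooth, it is supported in $T_i(I\times[-2,2])$, and $\|\chi_i\|_*\le h_i^{-\ep}$.
\item $\sum_ih_i^\ep\,\mathbf 1_{\Theta_i}\le q$.
\item Whenever $F_i$ has spectrum in the cone over $\supp\chi_i$,
\[
 \Big\|\sum_iF_i\Big\|_p\le q\Big(\sum_i\big(h_i^{-\ep}W_i\|F_i\|_p\big)^p\Big)^{1/p}.
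\]
\end{enumerate}
\end{definition}

The union of a $q$-admissible and a $q'$-admissible family is $(q+q')$-admissible.

\begin{lemma}\label{lem:local}
Let $\zeta_0$ be a regular point of $Y\subseteq X$. There is a neighborhood $\mathcal O$ of $\zeta_0$ in $\R^{k+1}$ such that for each $\omega\in C_c^\infty(\mathcal O)$ and each $q>0$ there is a $q$-admissible family with $\sum\chi_i=\omega$ in a neighborhood of $Y$.
\end{lemma}

\begin{proof}
Choose $\mathcal O$ so small that Lemma \ref{lem:leaves} applies on a neighborhood of its closure. Fix an integer $N\ge3$ with $N\ep>2k+3$. Let $t$ be a small parameter with $1/t\in\Z$. Constants may depend on everything except $t$. Put $\rho:=t^N$. We let either $l:=t^2$ (\emph{planks}) or $l:=\rho$ (\emph{cubes}); the choice is made in Step 3. Finally put
\[
 b:=\rho^2\ \text{ if }c=0,\qquad b:=\rho l\ \text{ if }c\ge1 .
\]
Then $\rho^2\le b\le\rho$.

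\emph{Step 1: blocks and cutoffs.} Let $V:=(v,\si)-\Phi(u)$. In each dimension, let $\vartheta$ be a smooth function supported in the unit ball whose integer translates sum to $1$. Let $\vartheta_0$ be a smooth function supported in the unit ball which equals $1$ near $0$. For $(a_i,z_i)\in\rho\Z^r\times l\Z^{m-r}$ define
\[
 \chi_i:=\omega\cdot\vartheta\Big(\frac{a-a_i}\rho\Big)\,\vartheta\Big(\frac{z-z_i}l\Big)\,\vartheta_0\Big(\frac Vb\Big)\,\vartheta_0\Big(\frac{\theta\cdot V}{\rho^2}\Big),
\]
and discard the $\chi_i$ which vanish identically. Clearly $\sum\chi_i=\omega$ near $Y$.

Let $\Lambda_i=(\Lambda_i',\Lambda_i'')$ be the first order Taylor polynomial of $\Phi=(\psi,\phi)$ at the point with coordinates $(a_i,z_i)$. Consider the affine functions
\[
 y_i:=y-a_i-\Gamma(a_i)z,\qquad V_i:=(v,\si)-\Lambda_i(u).
\]
By Lemma \ref{lem:leaves}(1), $\Phi-\Lambda_i$ vanishes on the leaf $y_i=0$, and $\theta\cdot(\Phi-\Lambda_i)$ vanishes there to second order. The gradient of $\Phi-\Lambda_i$ on this leaf is $O(|z-z_i|)$. Hence, for any fixed $K$, at all \emph{complex} points with $|y_i|\le K\rho$ and $|z-z_i|\le Kl$ we have
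\begin{equation}\label{eq:flat}
 a-a_i=O(\rho),\qquad \Phi-\Lambda_i=O(b),\qquad \theta\cdot(\Phi-\Lambda_i)=O(\rho^2).
\end{equation}
(If $c=0$, the second estimate is the same as the third.) Conversely, $|a-a_i|\le\rho$ implies $y_i=O(\rho)$. It follows that, for some constant $C_1$, the support of $\chi_i$ lies in the set
\[
 |y_i|\le C_1\rho,\qquad |z-z_i|\le l,\qquad |V_i|\le C_1b,\qquad |\theta\cdot V_i|\le C_1\rho^2 .
\]
Completing $\theta$ to a basis, we see that this set is comparable to a parallelepiped. Take affine coordinates in which the parallelepiped is the unit cube. By \eqref{eq:flat}, the four arguments of $\vartheta$ and $\vartheta_0$ are holomorphic and bounded on a fixed complex neighborhood of the cube. So $\chi_i$ has bounded derivatives in these coordinates, and $\|\chi_i\|_*\le C$.

Let $L_i$ be a real affine map which takes $I$ onto the parallelepiped
\[
 |y_i|\le C_1\rho,\qquad |z-z_i|\le l,\qquad |v-\Lambda_i'(u)|\le C_1b .
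\]
Put $h:=C_2b$ and $T_i(\eta,\si):=(L_i\eta,\Lambda_i''(L_i\eta)+h\si)$, where $\Lambda_i''$ is viewed as a function of $(u,v)$. On $L_i(\overline\D)$ both $v-\psi(u)$ and $\phi-\Lambda_i''$ are $O(b)$, by \eqref{eq:flat}. Fix the constant $C_2$ large enough. Then Lemma \ref{lem:leaves}(2) shows that $T_i$ is a strict block for small $t$, and $\supp\chi_i\subseteq T_i(I\times[-2,2])$. On the base $\Theta_i$ we have $a-a_i=O(\rho)$ and $z-z_i=O(l)$, so the bases have bounded overlap. Since $h\to0$ as $t\to0$, conditions (1) and (2) hold for small $t$.

\emph{Step 2: decoupling.} Let $F_i$ have spectrum in the cone over $\supp\chi_i$. We claim that
\begin{equation}\label{eq:step2}
 \Big\|\sum F_i\Big\|_p\le C\,t^{-2k-3}\rho^{-E}\Big(\sum\|F_i\|_p^p\Big)^{1/p},
\end{equation}
where $E:=\gamma_r$ for planks and $E:=\gamma_r+2(m-r)\beta$ for cubes.

We first group the $F_i$ according to $z_i$. Apply Lemma \ref{lem:trivial} with bump functions of $(z-z_i)/l$, multiplied by a bump function of $w$. At the cost $Cl^{-2(m-r)\beta}$ we may then assume that all $z_i$ equal one point $z_0$. For planks this cost is at most $Ct^{-2(m-r)}$. Next we use a smooth partition of unity in $w$ and the triangle inequality. At the cost $Ct^{-2}$ we may assume that $|w-w_0|\le t^2$ on all spectra.

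For a half-open cube $B$ of the grid $t^j\Z^r$, let $F_B$ be the sum of the $F_i$ with $a_i\in B$. Passing to the cubes with $j=2$ by the triangle inequality costs $Ct^{-2r}$. If $r=0$, we are done. Otherwise let $B$ have side $\varsigma=t^j$ with $2\le j<N$, and let $a_*$ be a corner of $B$. Let $\ell_*(u)$ be the affine function tangent to $g$ along the leaf $a=a_*$, and put
\[
 y_*:=y-a_*-\Gamma(a_*)z,\qquad \si_*:=\theta\cdot(v,\si)-\ell_*(u).
\]
On the spectrum of $F_B$ we have $a-a_*=O(\varsigma)$, $|z-z_0|\le t^2$, and $|\theta\cdot V|\le\rho^2\le\varsigma^2t^2$. As $\varsigma\le t^2$, Taylor's formula gives
\[
 y_*=A(a-a_*)+O(\varsigma t^2),\qquad \si_*=Q(y_*)+O(\varsigma^2t^2).
\]
Here $A=\partial y/\partial a$ and $Q=\frac12D_y^2g$ are evaluated at the point with coordinates $(a_*,z_0)$. Both stay in compact sets of nondegenerate matrices.

The functions
\[
 \tilde y:=\frac{wA^{-1}y_*}{w_0\varsigma},\qquad \tilde\si:=\frac{w\si_*}{w_0\varsigma^2}
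\]
are independent \emph{linear} functions on $\R^{k+2}$. Let $B'\subseteq B$ be a cube of side $\varsigma t$ with center $a_{B'}$. Since $w/w_0=1+O(t^2)$, on the spectrum of $F_{B'}$ we have
\[
 \tilde y=\frac{a_{B'}-a_*}\varsigma+O(t),\qquad \tilde\si=Q(A\tilde y)+O(t^2).
\]
The cylindrical form of Theorem \ref{thm:BD} yields
\[
 \|F_B\|_p\le Ct^{-\gamma_r-1/N}\Big(\sum_{B'\subseteq B}\|F_{B'}\|_p^p\Big)^{1/p}.
\]
We apply this for $j=2,\dots,N-1$, at a total cost of at most $Ct^{-1}\rho^{-\gamma_r}$. A cube with $j=N$ contains at most one $a_i$. This proves \eqref{eq:step2}.

\emph{Step 3: choice of $l$.} Since $h\le Ct^N$, we have $t^{-2k-3}=o(h^{-\ep})$ as $t\to0$. So condition (3) holds for small $t$, provided that
\begin{equation}\label{eq:goal}
 \rho^{-E}\le CW_i .
\end{equation}

In case (B) we take planks. Here $\gamma_r=r\beta$, because $r\le k$, and $|\det L_i|\le C\rho^r$. This gives \eqref{eq:goal}.

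In case (A) put $\kappa:=2/(p-2)$. Then
\[
 \gamma_r=\beta\max\{r,2r-2\kappa\},\qquad s_p=\beta(k-\kappa),\qquad 2\kappa\le\nu_n\le k .
\]
We distinguish three situations.
\begin{itemize}
\item If $c=0$, we take planks. Then $h=C_2\rho^2$, and $E=\gamma_r\le\beta(2k-2\kappa)=2s_p$.
\item If $c\ge1$ and $r\ge2\kappa-2$, we take cubes. Again $h=C_2\rho^2$. Since $m\le k-1$,
\[
 E=\beta\max\{2m-r,\,2m-2\kappa\}\le\beta(2k-2\kappa)=2s_p .
\]
\item If $c\ge1$ and $r<2\kappa-2$, we take planks. Then $h\le C_2\rho$ and $E=r\beta$. The integer $r$ is at most $\nu_n-3$, and $3\nu_n\le2(k+3)$ by \eqref{eq:pn}. So $r\le k-\nu_n/2\le k-\kappa$, that is, $E\le s_p$.
\end{itemize}
In each situation \eqref{eq:goal} holds.
\end{proof}

\begin{proposition}\label{prop:step}
For each $P\in\cH_d$ there is a $1$-admissible family with $\sum\chi_i=1$ in a neighborhood of $X_0(P)$.
\end{proposition}

\begin{proof}
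We prove the following by induction on $\dim Y$. For each compact definable $Y\subseteq X$, each $\omega\in C_c^\infty(\R^{k+1})$, and each $q>0$ there is a $q$-admissible family with $\sum\chi_i=\omega$ near $Y$.

If $Y$ is empty, we take the empty family. Otherwise let $Y'$ be as in Lemma \ref{lem:strata}. There is a $\frac q2$-admissible family such that $\omega':=\omega-\sum\chi_i$ vanishes near $Y'$. The compact set $Y\cap\supp\omega'$ consists of regular points. So near $Y$ we can write $\omega'=\omega_1+\dots+\omega_J$, where each $\omega_j$ is supported in a neighborhood as in Lemma \ref{lem:local}. Apply that lemma to each $\omega_j$, with $q/(2J)$ in place of $q$, and take the union of all families.
\end{proof}

We can now prove the main result on the roots.

\begin{theorem}\label{thm:main}
Assume \textup{(A)} or \textup{(B)}, and let $\ep>0$. There is a constant $C=C(k,d,p,\ep)$ with the following property. For each $P\in\cH_d$ and each $0<\delta\le1$ there is a finite family of blocks $T$ for $P$, and there are smooth functions $\chi_T$ supported in $T(\frac32I\times[-3,3])$, such that:
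\begin{enumerate}
\item $\delta\le h_T\le C\delta$ and $\sum_T\mathbf 1_{\Theta_T}\le C\delta^{-\ep}$.
\item $\sum_T\chi_T=1$ on $X_\delta(P)$, and $\|\chi_T\|_*\le C\delta^{-\ep}$.
\item Whenever $F_T$ has spectrum in the cone over $\supp\chi_T$,
\[
 \Big\|\sum_TF_T\Big\|_p\le C\delta^{-\ep}\Big(\sum_TW_T^p\|F_T\|_p^p\Big)^{1/p}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the family which Proposition \ref{prop:step} provides for a polynomial $P_0\in\cH_d$. Its $T_i$ are blocks for all $P$ near $P_0$, by Lemma \ref{lem:blocks}(3). Moreover, $\sum\chi_i=1$ on $X_\delta(P)$ for all $P$ near $P_0$ and all small $\delta$. The other admissibility conditions do not involve $P$.

By the compactness of $\cH_d$, finitely many such families serve for all $P$. Hence there is $\delta_*>0$ such that each $P\in\cH_d$ has a family $(T_i,\chi_i)$ which is $1$-admissible, except that its blocks need not be strict, and which satisfies
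\[
 h_i\ge\delta_*,\qquad \sum\chi_i=1\ \text{ on }X_{\delta_*}(P).
\]

Fix a smooth function $\chi_0$ supported in $\frac32I\times[-3,3]$ and equal to $1$ on $I\times[-2,2]$. Put $C:=\max\{1/\delta_*,\|\chi_0\|_*\}$. For $\delta>\delta_*$ the theorem holds with the identity block and $\chi_0$.

Now let $\delta\le\delta_*$. By induction we may assume that the theorem holds, with the same $C$ and for all polynomials, at all scales in $[2\delta,1]$. Apply it to each $P_{T_i}$ at the scale $\delta/h_i$. We obtain blocks $T'$ and functions $\chi_{T'}$, depending on $i$, and define
\[
 T:=T_iT',\qquad \chi_T:=\chi_i\cdot(\chi_{T'}\circ T_i^{-1}).
\]
By Lemma \ref{lem:blocks}(2), $T$ is a block for $P$ with $\delta\le h_T\le C\delta$. Furthermore,
\[
 \sum_T\mathbf 1_{\Theta_T}\le\sum_iC(\delta/h_i)^{-\ep}\mathbf 1_{\Theta_i}\le C\delta^{-\ep},\qquad
 \|\chi_T\|_*\le h_i^{-\ep}C(\delta/h_i)^{-\ep}=C\delta^{-\ep}.
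\]

Let $T_i(\eta,\si)\in X_\delta(P)\cap\supp\chi_i$. Then $\eta\in I$, $|\si|\le2$, and $\si$ is within $\delta/h_i\le1$ of a root of $P(T_i(\eta,\cdot))$. This root has modulus less than $5$, so it is a root of $P_{T_i}(\eta,\cdot)$. Therefore $\sum_{T'}\chi_{T'}(\eta,\si)=1$, and (2) follows.

Finally, $F_i:=\sum_{T'}F_{T_iT'}$ has spectrum in the cone over $\supp\chi_i$. We apply the admissibility condition (3) to the $F_i$. Then we apply the induction hypothesis to each $F_i$, after the linear change of variables induced by $T_i$. The resulting factor in front of $\|F_T\|_p$ is
\[
 h_i^{-\ep}W_i\cdot C(\delta/h_i)^{-\ep}W_{T'}=C\delta^{-\ep}W_T .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:nocone}
The theorem also holds for functions on $\R^{k+1}$, with the sets $\supp\chi_T$ in place of the cones over them. One omits the variable $w$ in the proof.
\end{remark}

\subsection{G\r{a}rding hyperbolic operators}

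Let $S(\tau,\xi)$ be a polynomial of degree $d$ on $\R\times\R^n$, with principal part $S_d$ and $S_d(1,0)=1$. It is \emph{hyperbolic} in the sense of G\r{a}rding \cite{Garding} if the roots of $S(\cdot,\xi)$ have bounded imaginary parts for $\xi\in\R^n$. In that case the roots $\la_1(\xi),\dots,\la_d(\xi)$ of $S_d(\cdot,\xi)$ are real. We put $D_t=-i\partial_t$ and
\[
 \Pi(z,\xi):=\prod_{j=1}^d(1+|z-\la_j(\xi)|).
\]
By Svensson's theorem \cite{Svensson}, see also \cite[Section 12.4]{Hormander},
\begin{equation}\label{eq:Svensson}
 \sum_\alpha|\partial^\alpha S(\tau,\xi)|\le C|S_d(\tau+i,\xi)|,\qquad(\tau,\xi)\in\R^{1+n}.
\end{equation}

\begin{lemma}\label{lem:Svensson}
Let $S$ be hyperbolic and let $\gamma$ be large. Then $|S(z,\xi)|$ is comparable to $\Pi(z,\xi)$ whenever $\xi$ is real and $|z-\la_j(\xi)|\ge\gamma$ for all $j$.
\end{lemma}

\begin{proof}
By \eqref{eq:Svensson}, $S/S_d$ is uniformly bounded on the boundary of the union of the unit discs about the $\la_j(\xi)$. It tends to $1$ as $z\to\infty$. By Cauchy's formula, $|S/S_d-1|\le\frac12$ if the distance from $z$ to the $\la_j(\xi)$ is large enough.
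\end{proof}

\begin{theorem}\label{thm:operators}
Let $S$ be hyperbolic and $n\ge2$. Let $M(t,\xi)$ be a solution of $S(D_t,\xi)M=0$ whose Cauchy data $D_t^jM(0,\xi)$, $j<d$, are polynomials in $\xi$. Assume that, for some $\mu\in\R$,
\begin{equation}\label{eq:L2}
 |M(t,\xi)|\le Ce^{Ct}(1+|\xi|)^\mu,\qquad t\ge0,\ \xi\in\R^n .
\end{equation}
If $p_n\le p<\infty$ and $s>\mu+s_p$, then
\[
 \|M(t,D)f\|_{L^p([0,1]\times\R^n)}\le C'\|f\|_{W^{s,p}(\R^n)} .
\]
\end{theorem}

Condition \eqref{eq:L2} says that $M(t,D)$ loses at most $\mu$ derivatives in $L^2$. It always holds for some $\mu$.

\begin{proof}
\emph{Step 1: reductions.} For $0\le t\le1$ the kernel of $M(t,D)$ is supported in a fixed ball, by the Paley--Wiener theorem. By the localization principle for $W^{s,p}$ \cite[2.4.7]{Triebel}, we may assume that $f$ is supported in a unit ball. Then $\|f\|_{W^{s,2}}\le C\|f\|_{W^{s,p}}$.

We decompose $f$ dyadically and into finitely many sectors in frequency. The low frequencies are harmless, since $M$ is smooth. After a linear change of $x$, we may assume that
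\[
 P(\eta,\si):=S_d(\si,\eta,1)\in\cH_d
\]
and that $f$ is a Schwartz function with spectrum in $\{Rw(\eta,1):\eta\in I,\ 1\le w\le4\}$, where $R$ is large. Fix $\varphi\in C_c^\infty(\R)$ with $\varphi=1$ on $[0,1]$, and put $U:=\varphi(t)M(t,D)f$. It suffices to prove, for all small $\ep>0$, that
\begin{equation}\label{eq:dyadic}
 \|U\|_{L^p(\R^{1+n})}\le C_\ep R^{\mu+s_p+C_0\ep}\big(\|f\|_p+\|f\|_2\big),
\end{equation}
with $C_0$ depending only on $n$ and $d$.

\emph{Step 2: the Fourier transform in time.} There is a polynomial $Q(z,\xi)$, of degree less than $d$ in $z$, such that with $G:=Q/S$ and large $\gamma$
\[
 M(t,\xi)=\frac1{2\pi i}\oint e^{itz}G(z,\xi)\,dz,\qquad
 G(z,\xi)=i\int_0^\infty e^{-itz}M(t,\xi)\,dt\quad\text{for }\Im z=-\gamma .
\]
Here the contour surrounds all roots of $S(\cdot,\xi)$. Let $|\xi|$ be comparable to $R$. By \eqref{eq:L2} and Lemma \ref{lem:Svensson},
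\begin{equation}\label{eq:Q}
 |Q(z,\xi)|\le CR^\mu\,\Pi(z,\xi)
\end{equation}
on the line $\Im z=-\gamma$. The degree of $Q$ is bounded, and $\Pi$ changes by a bounded factor under bounded shifts of $z$. So \eqref{eq:Q} holds in the whole strip $|\Im z|\le\gamma$.

The Fourier transform of $\varphi M$ in $t$ is
\begin{equation}\label{eq:FT}
 \mathcal M(\tau,\xi)=\frac1{2\pi i}\oint\hat\varphi(\tau-z)G(z,\xi)\,dz .
\end{equation}
The function $\hat\varphi$ decreases rapidly in the strip. If the contour is the boundary of the union of the discs of radius $\gamma$ about the $\la_j(\xi)$, we find
\begin{equation}\label{eq:tail}
 |\mathcal M(\tau,\xi)|\le C_NR^\mu\big(1+\min_j|\tau-\la_j(\xi)|\big)^{-N}\quad\text{for all }N .
\end{equation}
We may also take the two lines $\Im z=\pm\gamma$ as contour. On them $|G|\le CR^\mu$.

\emph{Step 3: decoupling.} We apply Theorem \ref{thm:main} in case (A) with $\delta=R^{\ep-1}$, in the coordinates $\xi=Rw(\eta,1)$, $\tau=Rw\si$. On the spectrum of $U$ the function $1-\sum\chi_T$ is $O(R^{2\ep})$, and it vanishes unless $|\tau-\la_j(\xi)|\ge R^\ep$ for all $j$. By \eqref{eq:tail} and the inequalities of Hausdorff--Young and H\"older,
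\[
 \Big\|U-\sum_T\chi_T(D)U\Big\|_p\le C_NR^{-N}\|f\|_2\quad\text{for all }N .
\]
Since $W_T\le R^{s_p}$, we conclude that
\begin{equation}\label{eq:decoupled}
 \|U\|_p\le CR^{s_p+\ep}\Big(\sum_T\|\chi_T(D)U\|_p^p\Big)^{1/p}+C_NR^{-N}\|f\|_2 .
\end{equation}

\emph{Step 4: a single block.} Fix $T$ and put $H:=Rh_T$, so that $R^\ep\le H\le CR^\ep$. We now write $\xi=Rw(L_T\eta,1)$. Then $(w\eta,w)$ are linear coordinates on $\R^n$, and $\ell(\xi):=Rw\,\ell_T(\eta)$ is a linear function of $\xi$. Let $\Delta$ be the set where $\eta\in\frac74I$ and $\frac12\le w\le5$.

By the definition of a block, the polynomial $\eta\mapsto P(T(\eta,2))$ has no zero in $\D$. Its degree is at most $d$. Factoring it on the complex lines through $0$, we see that its modulus on $\frac74I$ is comparable to its modulus at $0$, with constants depending only on $d$. Every root $\si_j$ of $P(T(\eta,\cdot))$ satisfies $|\si_j|\le1$ or $|\si_j|\ge5$, so $|2-\si_j|$ is comparable to $1+|\si_j|$. Consequently,
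\[
 \prod_{j=1}^d\big(H+|\la_j(\xi)-\ell(\xi)|\big)
\]
is comparable on $\Delta$ to a constant $K_T$.

Let $|\Re z|\le13H$ and $\Im z=\pm\gamma$. By Lemma \ref{lem:Svensson} and \eqref{eq:Q}, on $\Delta$ we have
\[
 C^{-1}H^{-d}K_T\le|S(\ell(\xi)+z,\xi)|\le CK_T,\qquad |Q(\ell(\xi)+z,\xi)|\le CR^\mu K_T .
\]
Both functions are polynomials of bounded degree in $(w\eta,w)$. In these coordinates $\Delta$ is a fixed set, so their derivatives obey the same upper bounds. Hence the derivatives of order $j$ of
\[
 G_z(\xi):=G(\ell(\xi)+z,\xi)
\]
in these coordinates are $O(R^\mu H^{d(j+1)})$ on $\Delta$.

Let $\varrho_T$ be a fixed smooth function of $(\eta,w)$ which is supported in the interior of $\Delta$ and equals $1$ for $\eta\in\frac32I$, $1\le w\le4$. Put $f_T:=\varrho_T(D)f$. Multiplying $G_z$ by a slightly larger cutoff and estimating the $L^1$-norm of the kernel, we get
\begin{equation}\label{eq:Gz}
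 \|G_z(D)f_T\|_p\le CR^\mu H^{d(n+2)}\|f_T\|_p .
\end{equation}

In $\chi_T(D)U$ we may replace $f$ by $f_T$. In \eqref{eq:FT} we integrate over the two lines and substitute $\ell(\xi)+z$ for $z$. On the spectrum of $\chi_T(D)U$ we have $|\tau-\ell(\xi)|\le12H$. As in Step 3, the part $|\Re z|>13H$ of the integral therefore contributes $O(R^{-N}\|f_T\|_2)$ to $\|\chi_T(D)U\|_p$. The remaining part is $\chi_T(D)$ applied to
\[
 \frac1{2\pi i}\int_{|\Re z|\le13H,\ \Im z=\pm\gamma}\varphi(t)\,e^{itz}\,e^{it\ell(D)}G_z(D)f_T\,dz .
\]
The operator $e^{it\ell(D)}$ is a translation. By \eqref{eq:Gz} and $\|\chi_T\|_*\le CR^\ep$,
\[
 \|\chi_T(D)U\|_p\le CR^{\mu+(d(n+2)+2)\ep}\|f_T\|_p+C_NR^{-N}\|f_T\|_2 .
\]

Finally, the bases $\Theta_T$ have overlap $O(R^\ep)$. By Lemma \ref{lem:trivial},
\[
 \sum_T\|f_T\|_p^p\le CR^\ep\|f\|_p^p,\qquad \sum_T\|f_T\|_2^2\le CR^\ep\|f\|_2^2 .
\]
Inserting these bounds in \eqref{eq:decoupled} and using $p\ge2$, we obtain \eqref{eq:dyadic}.
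\end{proof}

\subsection{Symmetric hyperbolic systems}

Let $A_1,\dots,A_n,B$ be complex $d\times d$ matrices and $A(\xi):=\sum\xi_jA_j$. The system
\begin{equation}\label{eq:system}
 \partial_tU=\sum_{j=1}^nA_j\partial_jU+BU,\qquad U(0)=f,
\end{equation}
is \emph{strongly hyperbolic} if $\sup_{\xi\in\R^n}\|e^{iA(\xi)}\|<\infty$. This holds if the $A_j$ are Hermitian, or become Hermitian after a change of basis. Examples are Maxwell's equations in a crystal, anisotropic elasticity, and linearized magnetohydrodynamics.

\begin{theorem}\label{thm:systems}
Let \eqref{eq:system} be strongly hyperbolic, $n\ge2$, and $p_n\le p<\infty$. Then
\begin{align*}
 \|U\|_{L^p([0,1]\times\R^n)}&\le C\|f\|_{W^{s,p}}&&\text{for }s>s_p,\\
 \Big\|\sup_{0\le t\le1}|U(t,\cdot)|\Big\|_{L^p(\R^n)}&\le C\|f\|_{W^{s,p}}&&\text{for }s>s_p+\tfrac1p .
\end{align*}
\end{theorem}

\begin{proof}
By Duhamel's formula, $M(t,\xi):=e^{t(iA(\xi)+B)}$ satisfies $\|M\|\le Ce^{C|t|}$ for all real $t$ and $\xi$. Hence $S(\tau,\xi):=\det(\tau-A(\xi)+iB)$ is hyperbolic. By the Cayley--Hamilton theorem, Theorem \ref{thm:operators} applies to the entries of $M$ with $\mu=0$, and to those of $\partial_tM$ with $\mu=1$. This gives the first estimate. The second follows by applying
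\[
 \sup_t|U|^p\le\int_0^1\big(|U|^p+p|U|^{p-1}|\partial_tU|\big)\,dt
\]
and H\"older's inequality to the dyadic pieces of $U$.
\end{proof}

\begin{remark}\label{rem:optimal}
The exponent $s_p$ is optimal, and not only for the wave equation. Let $B=0$. Suppose that, on some open cone, $A(\xi)$ has a smooth eigenvalue $\la$ whose Hessian has rank $n-1$, with a smooth unit eigenvector $\mathbf e$ which is homogeneous of degree $0$. Take
\[
 \hat f(\xi)=e^{-i\la(\xi)/2}\varrho(\xi/R)\,\mathbf e(\xi),
\]
where $\varrho\ge0$ is a bump function with small support in the cone. By stationary phase, $\|f\|_p\le CR^{(n+1)/2-1/p}$. On the other hand, $|U|\ge cR^n$ within distance $c/R$ of $(t,x)=(\frac12,0)$. So \eqref{eq:LS} fails for $s<s_p$.
\end{remark}

The usual passage from local smoothing to Bochner--Riesz means is now available for elliptic systems with arbitrary multiplicities. We reach the classical critical index.

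\begin{corollary}
Let $\mathcal L(\xi)$ be a Hermitian matrix of quadratic forms on $\R^n$ which is positive definite for $\xi\ne0$. If $p_n\le p<\infty$ and $\alpha>n(\frac12-\frac1p)-\frac12$, then $(1-\mathcal L(D))_+^\alpha$ is bounded on $L^p$ and on $L^{p/(p-1)}$.
\end{corollary}

\begin{proof}
The condition on $\alpha$ says that $\alpha>s_p$. Fix $s\in(s_p,\alpha)$. Since the symbol has compact support, we may assume that $f$ has spectrum in a fixed ball. Theorem \ref{thm:operators} applies to the entries of $\cos(t\sqrt{\mathcal L(\xi)})$, with $S=\det(\tau^2-\mathcal L(\xi))$ and $\mu=0$. After rescaling it gives
\[
 2^{-j}\int_0^{2^j}\big\|\cos\big(t\sqrt{\mathcal L(D)}\big)f\big\|_p\,dt\le C2^{js}\|f\|_p,\qquad j\ge0 .
\]
Now $(1-r^2)_+^\alpha=\int_0^\infty a(t)\cos(tr)\,dt$ with $|a(t)|\le C(1+t)^{-\alpha-1}$. Summing over $j$ gives the bound on $L^p$. The other bound follows by duality.
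\end{proof}

\subsection{Smooth hypersurfaces}

Case (B) of Theorem \ref{thm:main} is of interest already for $d=1$. For a parallelepiped $\Theta\subseteq\R^k$, let $F_\Theta$ denote the Fourier restriction of $F$ to $\Theta\times\R$.

\begin{corollary}\label{cor:smooth}
Let $\phi\in C^\infty(\R^k)$ be real valued, $2\le p\le2(k+2)/k$, and $\ep>0$. There is $C$ such that for each $0<\delta\le1$ the cube $I$ has a cover by parallelepipeds $\Theta$ with the following properties.
\begin{enumerate}
\item The overlap is at most $C\delta^{-\ep}$.
\item On each $\Theta$, the function $\phi$ is within $C\delta$ of an affine function.
\item For each $F$ with spectrum in $\{(\eta,\si):\eta\in I,\ |\si-\phi(\eta)|\le\delta\}$,
\[
 \|F\|_p\le C\delta^{-\ep}\Big(\sum_\Theta|\Theta|^{1-p/2}\|F_\Theta\|_p^p\Big)^{1/p}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Use a smooth partition of unity on cubes of side $\delta^\ep$ and the triangle inequality, at the cost $C\delta^{-k\ep}$. On the double of each cube, $\phi$ is within $C_1\delta$ of its Taylor polynomial $\phi_0$ of degree $\lceil1/\ep\rceil$. Rescale the cube to $I$. Then $|\phi_0|\le C_2$ on $\D$, uniformly in the cube and in $\delta$, and we may assume that $C_2\ge C_1+1$.

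After dividing $\si$ by $C_2$, apply Theorem \ref{thm:main}, case (B), and Remark \ref{rem:nocone} to the polynomial $\si-\phi_0/C_2\in\cH_1$. The bases of the blocks, taken back to the original coordinates, satisfy (1) and (2). The piece of $F$ belonging to a block $T$ with base $\Theta$ is obtained from $F_\Theta$ by a multiplier of norm $O(\delta^{-\ep})$. Moreover, $W_T^p\le C|\Theta|^{1-p/2}$. This gives (3) with $(k+2)\ep$ in place of $\ep$, and $\ep$ is arbitrary.
\end{proof}

\end{document}
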